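\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\boms}{\overline{\Omega^*}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal transport between degenerate densities]
{Boundary regularity for optimal transport between degenerate densities in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study optimal transport between bounded convex domains in $\R^n$ when the densities vanish like powers of the distance to the boundary. We prove uniform obliqueness, a boundary expansion of the potential, and the optimal global regularity of the map. Jhaveri and Savin obtained such an expansion for uniformly convex $C^{1,1}$ domains in the plane. Our result holds for all convex $C^{1,1}$ domains in every dimension. It also holds for $C^{1,\sigma}$ domains above an explicit threshold, which cannot be lowered when $n\le5$. For arbitrary convex domains, the potential on the side where the density vanishes faster is in $W^{2,r}$ for every finite $r$.
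\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem
\begin{equation}\label{MA}
\left\{\begin{array}{ll}
g(Du)\det D^2u=f&\quad\text{in }\Om,\\
Du(\Om)=\Om^*,&
\end{array}\right.
\end{equation}
where $\Om,\Om^*\subset\R^n$, $n\ge2$, are bounded convex domains, and $f,g$ are densities of equal mass of the form
\begin{equation}\label{dens}
f=f_0\,d^{\alpha},\qquad g=g_0\,d_*^{\beta},\qquad 0\le\alpha\le\beta,\quad \beta>0.
\end{equation}
Here $d,d_*$ are the distances to $\pom,\pom^*$, and $f_0,g_0$ are positive and H\"older continuous on $\bom,\boms$. The solution $u$ is the Brenier potential \cite{B}, and $v$ denotes the dual potential. Since $u$ and $v$ can be exchanged, the ordering $\alpha\le\beta$ is no restriction. Such densities describe the filling of a hole with a pile of sand \cite{JS}. They also arise in the construction of complete Calabi--Yau metrics \cite{CTY}.

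For positive densities the boundary theory is well developed. Global regularity in smooth, uniformly convex domains is due to Delano\"e \cite{De}, Caffarelli \cite{C96} and Urbas \cite{U}. Chen, Liu and Wang treated convex $C^{1,1}$ domains \cite{CLW1}, and planar convex $C^{1,\sigma}$ domains \cite{CLW2}. Collins and Tong \cite{CT} reached $C^{1,\sigma}$ domains in all dimensions by a monotonicity formula. For Sobolev estimates in arbitrary convex domains, see \cite{SY,CT,CLiW}.

Less is known when the densities vanish. Jhaveri and Savin \cite{JS} proved in all dimensions that $Du$ is globally H\"older continuous with a small exponent, and they classified the solutions in a half-space. They found the precise boundary behaviour when $n=2$ and both domains are uniformly convex and $C^{1,1}$. Later work on degenerate densities concerns cones and domains with flat sides \cite{CT,CFT,LLMZ}. To our knowledge, the case of curved boundaries in dimensions $n\ge3$ has remained open, even for smooth, uniformly convex domains.

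We settle this case by means of the iteration idea of \cite{CLW2}. In that argument, a lower bound for the depth of a sub-level set gives a tangential estimate for one potential. By duality this improves the depth bound for the other potential, and the roles are then reversed. For the densities \eqref{dens} the two sides are not symmetric, and we show that the iteration can always be started from $v$.

Set
\[
\gamma=\frac{1+\alpha}{1+\beta},\qquad p=\frac1{1+\gamma},\qquad q=\frac{\gamma}{1+\gamma},
\]
\[
\sigma_0=p-q=\frac{\beta-\alpha}{2+\alpha+\beta},\qquad
\sigma_1=\min\Big\{\frac{n+\alpha}{n+\beta},\ \frac{(n-2)(\beta-\alpha)}{(2+\alpha)(n+\beta)}\Big\}.
\]
For $z\in\pom$, let $\nu$ and $\nu^*$ be the unit inner normals of $\Om$ at $z$ and of $\Om^*$ at $Du(z)$. Our first result gives the boundary behaviour.

\begin{theorem}\label{T1}
Let $\lambda\in(0,1)$, $\lambda\le2q$. Assume that $f_0\in C^{0,\lambda}(\bom)$, $g_0\in C^{0,\lambda/(2q)}(\boms)$, $\pom^*\in C^{1,\lambda/(2q)}$ and $\pom\in C^{1,\sigma}$, where
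\begin{equation}\label{sig}
\sigma_0+\lambda\le\sigma\le1,\qquad \sigma>\sigma_1 .
\end{equation}
Then the following hold, with $C$ depending only on the densities, the domains and the exponents.
\begin{itemize}
\item[$(i)$] At every $z\in\pom$ we have $\chi:=\nu\cdot\nu^*\ge C^{-1}$. Write $x=z+x'+x_n\nu^*/\chi$ with $x'\perp\nu$. There are a symmetric matrix $C^{-1}I\le A\le CI$ on $\nu^\perp$ and a number $C^{-1}\le m\le C$ such that, in $\bom$,
\begin{multline}\label{expan}
\Big|u(x)-u(z)-Du(z)\cdot(x-z)-\frac12Ax'\cdot x'-\frac m{1+\gamma}x_n^{1+\gamma}\Big|\\
\le C\big(|x'|^2+x_n^{1+\gamma}\big)^{1+\lambda/2}.
\end{multline}
\item[$(ii)$] In $\Om$,
\begin{equation}\label{twoside}
C^{-1}d^\gamma\le d_*(Du)\le Cd^\gamma,\qquad C^{-1}d^{\gamma-1}\le|D^2u|\le Cd^{\gamma-1}.
\end{equation}
Hence $u\in C^{1,\gamma}(\bom)$, and this exponent is optimal if $\alpha<\beta$. For $1\le r<\infty$, $u\in W^{2,r}(\Om)$ if and only if $r(1-\gamma)<1$.
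\item[$(iii)$] $v\in C^{2,\lambda'}(\boms)$, where $\lambda'=\lambda$ if $\alpha=\beta$, and $\lambda'=\min\{\lambda,\frac1\gamma-1\}$ if $\alpha<\beta$. The map $Du:\pom\to\pom^*$ is a $C^{1,\lambda'}$ diffeomorphism.
\end{itemize}
\end{theorem}

Since $\sigma_0+2q=1$ and $\sigma_1<1$, the theorem applies to all convex $C^{1,1}$ domains, for all $n,\alpha,\beta$. The assumptions on $f_0,g_0$ and the remainder in \eqref{expan} match those of the planar result \cite[Theorem 1.2]{JS}. The second condition in \eqref{sig} follows from the first when $n\le5$, and also when $\alpha=\beta$; see Remark \ref{Rsig}.

Our second result needs no regularity of the domains. In this generality the previous estimate was $C^{1,\delta}$ for a small $\delta$ \cite[Theorem 1.1]{JS}.

\begin{theorem}\label{T2}
Let $\Om,\Om^*$ be any bounded convex domains, and assume \eqref{dens}. Then $|D^2v|\le C_\eps d_*^{-\eps}$ in $\Om^*$ for every $\eps>0$. Hence $v\in W^{2,r}(\Om^*)\cap C^{1,1-\eps}(\boms)$ for all $r<\infty$ and $\eps\in(0,1)$. If $\alpha=\beta$, the same holds for $u$.
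\end{theorem}

Our third result shows that the number $\sigma_0$ cannot be lowered. No such obstruction occurs for positive densities.

\begin{theorem}\label{T3}
Let $\alpha<\beta$ and $0<\sigma<\sigma_0$. Suppose that $\Om$ coincides with $\{x_n>|x'|^{1+\sigma}\}$ near the origin. Then, for every bounded convex $\Om^*$ and all densities \eqref{dens},
\[
\liminf_{\Om\ni x\to0}\frac{d_*(Du(x))}{d(x)^\gamma}=0 .
\]
\end{theorem}

We do not treat the endpoint $\sigma=\sigma_0$. For $n\ge6$ there are exponents with $\sigma_1>\sigma_0$, and we do not know whether the condition $\sigma>\sigma_1$ is then needed. It is used only to prove obliqueness.

The rest of the paper is arranged as follows. In \S2 we estimate the depth of sub-level sets, prove a directional estimate, and deduce obliqueness. Theorem \ref{T1} is proved in \S3, and Theorems \ref{T2} and \ref{T3} in \S4.

\section{Preliminary}

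Constants, including those implicit in $\lesssim$ and $\approx$, depend on the data but not on the base point or the height of a sub-level set. An estimate containing $\eps$ holds for every small $\eps>0$, with a constant depending on $\eps$. We regard $d,d_*$ as signed distances, positive inside. They are then concave and $1$-Lipschitz on $\R^n$. Unless stated otherwise, the domains in this section are only bounded and convex.

\subsection{Sub-level sets}

Let $\mu=f\,dx$ on $\Om$ and $\mu^*=g\,dy$ on $\Om^*$. We extend the potentials to $\R^n$ by
\[
u(x)=\max_{y\in\boms}\{x\cdot y-v(y)\},\qquad v(y)=\max_{x\in\bom}\{x\cdot y-u(x)\}.
\]
Put $P(x,y)=u(x)+v(y)-x\cdot y$, so that $P\ge0$ if $x\in\bom$ or $y\in\boms$. For $z\in\bom$ write $z^*=Du(z)$, and define
\[
S_h(z)=\{x\in\bom:P(x,z^*)\le h\},\qquad S_h^*(z)=\{y\in\boms:P(z,y)\le h\}.
\]
Let $\HH=\{x_n>0\}$. We use three known results.

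\begin{itemize}
\item[(A)] \cite[\S\S2--3]{JS}. The maps $Du:\bom\to\boms$ and $Dv:\boms\to\bom$ are H\"older continuous and inverse to each other. There is $K\ge1$ such that $S^*_{h/K}(z)\subset Du(S_h(z))\subset S^*_{Kh}(z)$, or equivalently
\begin{equation}\label{qs}
P(x,z^*)\le KP(z,x^*)\qquad\text{for all }x,z\in\bom .
\end{equation}
\item[(B)] \cite{C90}. A strictly convex Alexandrov solution of $\det D^2w=F$, with $F\in C^{0,\theta}$ positive and $0<\theta<1$, is locally $C^{2,\theta}$. The estimates depend only on $n,\theta$, bounds for $w$ and $\|\log F\|_{C^{0,\theta}}$, the modulus of convexity, and the subdomain.
\item[(C)] \cite[Theorem 1.4]{JS}. Let $w$ be convex, and suppose that $Dw$ pushes $\Theta x_n^\alpha\,dx$ on $\HH$ to $y_n^\beta\,dy$ on $\HH$, where $\Theta>0$. Then in $\HH$, up to an affine function of $x'$, $w$ equals
\begin{equation}\label{prof}
\Phi(x)=\frac12Ax'\cdot x'+\frac m{1+\gamma}x_n^{1+\gamma},\qquad A>0,\quad \gamma m^{1+\beta}\det A=\Theta .
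\end{equation}
(This is stated for $\Theta=1$; multiply $w$ by a constant.)
\end{itemize}

By (A), $u,v$ are strictly convex on $\bom,\boms$. Hence $u,v\in C^1(\R^n)$, with $Du(\R^n)=\boms$ and $Dv(\R^n)=\bom$. By (B), they are $C^2$ in $\Om,\Om^*$.

We say that the problem is \emph{normalised at $z$} if, after translations, $z=z^*=0$ and $u(0)=v(0)=0$. Then $u,v\ge0$. We drop $z$ from the notation and define the depths
\[
a_h=\max_{S_h}d,\qquad b_h=\max_{S_h^*}d_* .
\]
Lemmas \ref{Lsec}, \ref{Lprod} and \ref{Ldir} do not use $\alpha\le\beta$, so they also hold with $u$ and $v$ exchanged.

\begin{lemma}\label{Lsec}
Normalise at $z\in\bom$. Let $h>0$, $0<t\le1$ and $\delta=1/(1+K)$.
\begin{itemize}
\item[$(i)$] $tS_h\subset S_{th}$, $a_{th}\ge ta_h$, and $u(tx)\le t^{1+1/K}u(x)$ for $x\in\bom$.
\item[$(ii)$] $|x\cdot y|\lesssim h$ for $x\in S_h$, $y\in S_h^*$. Hence $|S_h||S_h^*|\lesssim h^n$, and
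\begin{equation}\label{tri}
P(x,y)\lesssim P(x,z^*)+P(z,y)\qquad\text{on }\bom\times\boms .
\end{equation}
\item[$(iii)$] $a_h^\alpha|S_h|\approx\mu(S_h)\approx\mu(S_{2h})\approx\mu^*(S_h^*)\approx b_h^\beta|S_h^*|$.
\item[$(iv)$] $\diam S_h+\diam S_h^*\lesssim h^\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two claims in $(i)$ follow from the convexity of $u$ and the concavity of $d$. Since $x\cdot Du(x)=u(x)+v(x^*)$, \eqref{qs} gives
\begin{equation}\label{psi}
(1+1/K)u\le x\cdot Du\le(1+K)u\qquad\text{in }\bom,
\end{equation}
which proves the third.

In $(ii)$, clearly $x\cdot y\le2h$. Write $y=\xi^*$ with $\xi\in S_{Kh}$, and let $\zeta=(x+\xi)/2$. As $0\le u\le Kh$ on $[\xi,x]$, we have $|\zeta^*\cdot(x-\xi)|\le2Kh$, so $P(\xi,\zeta^*)\le2Kh$. By \eqref{qs},
\[
u(\zeta)-u(\xi)-\tfrac12y\cdot(x-\xi)=P(\zeta,\xi^*)\le2K^2h .
\]
Since $y\cdot\xi\ge0$, we get $x\cdot y\ge-Ch$. This gives \eqref{tri}, and the volume bound follows from John's lemma.

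If $\hat x\in S_h$ and $d(\hat x)=a_h$, then $d\ge a_h/2$ on $(S_h+\hat x)/2\subset S_h$. Thus $\mu(S_h)\approx a_h^\alpha|S_h|$. The rest of $(iii)$ follows from $(i)$ and (A).

Finally, by $(i)$ the set $S_{Ct^{1+1/K}}$ contains $t\bom$, and hence a ball of radius $ct$. By $(ii)$, $|y|\lesssim t^{1/K}$ on the dual set of the same height. By symmetry this proves $(iv)$.
\end{proof}

\begin{remark}\label{Rinv}
The inequality \eqref{qs} is invariant under affine changes of $x$ and multiplication of $u$ by a constant, with the dual change of $y$. Suppose that after such a rescaling $|u|\le C$ in $B_{2R}$, and $\Om\cap B_R$ contains a ball of radius $c$. The proof of $(iv)$ then gives $\diam S_h^*(\zeta)\le C'h^\delta$ for $\zeta\in\bom\cap B_R$ and $h\le1$. As $P(x,\zeta^*)\le C'|x-\zeta|$, it also bounds $Du$ in $C^{0,\delta}(\bom\cap B_R)$. Here $C'$ depends only on $K,R,c,C$. The dual statement controls $Dv$ and the modulus of convexity of $u$.
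\end{remark}

\subsection{Depth estimates}

\begin{lemma}\label{Lprod}
Normalise at $z\in\pom$, and let $\nu$ be the unit inner normal of a supporting plane of $\Om$ there. Then
\begin{equation}\label{ab}
a_hb_h\le b_h\max_{S_h}x\cdot\nu\lesssim h .
\end{equation}
If both boundaries are $C^1$, then $a_hb_h\lesssim(\nu\cdot\nu^*+o(1))h$ as $h\to0$. If also $\nu\cdot\nu^*\ge c>0$, then $a_hb_h\gtrsim h$ for small $h$.
\end{lemma}

\begin{proof}
Since $Dv\in\bom$, the function $v$ is nondecreasing in the direction $\nu$. Take $y\in S_h^*$ with $d_*(y)=b_h$, and let $y_-=y-\ell\nu\in\pom^*$, $\ell>0$. Then $y_-\in S_h^*$ and $\ell\ge b_h$. By Lemma \ref{Lsec}$(ii)$, $\ell\,x\cdot\nu\lesssim h$ on $S_h$. As $d(x)\le x\cdot\nu$, this proves \eqref{ab}. In the $C^1$ case the normal at $y_-$ is $\nu^*+o(1)$. Thus $b_h\le\ell(\nu\cdot\nu^*+o(1))$, which gives the second claim.

For the last claim, let $\hat y\in\pom^*$ be nearest to the centre of mass of $S_h^*$, and let $e=\nu^*+o(1)$ be the inner normal at $\hat y$. The function $(y-\hat y)\cdot e$ is nonnegative on $S_h^*$ and is at most $b_h$ at the centre of mass. It is therefore at most $(n+1)b_h$ on $S_h^*$. Since $0\in S_h^*$, we get $y\cdot e\lesssim b_h$ on $KS_h^*\supset Du(S_h)$. As $e\cdot\nu\ge c/2$, there is $t>0$ with $u(te)=h$ and $d(te)\gtrsim t$. Then $h\le te\cdot Du(te)\lesssim a_hb_h$.
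\end{proof}

Put
\[
p_1=\frac{n+\beta}{2n+\alpha+\beta},\qquad q_1=1-p_1,\qquad \kappa=(n+\alpha)p_1=(n+\beta)q_1 .
\]
The next lemma starts the iteration. Inequality \eqref{mono} below is the monotonicity formula of Collins and Tong \cite[\S3]{CT}, which we derive for the present weights. A count of good and bad scales, as at the end of the proof, is also used in \cite{CLiW}.

\begin{lemma}\label{Ldepth}
Normalise at $z\in\pom$, and let $h\le1$. If $\alpha<\beta$, then $b_h\gtrsim h^{q_1}$. If $\alpha=\beta$, then $a_hb_h\gtrsim h$ and $a_h,b_h\gtrsim h^{1/2+\eps}$.
\end{lemma}

\begin{proof}
In $\Om$ let $\psi=x\cdot Du$, $X=D^2u\,x\cdot x$ and $Y=(D^2u)^{-1}Du\cdot Du$. Then $x\cdot D\psi=\psi+X$ and $XY\ge\psi^2$. By \eqref{psi},
\[
I(h):=\int(h-\psi)_+\,d\mu\approx h\mu(S_h).
\]
For $t<1$ we have $t\Om\subset\Om$ and $d(tx)\ge td(x)$, so
\[
\int_\Om(h-\psi(tx))_+d(x)^\alpha dx\le t^{-n-\alpha}\int_\Om(h-\psi(x))_+d(x)^\alpha dx .
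\]
Subtract the common value at $t=1$, divide by $1-t$, and let $t\uparrow1$. Fatou's lemma applies because $\psi(tx)\le\psi(x)$. By Lemma \ref{Lsec}$(iv)$, $f_0$ and $g_0$ oscillate by at most $Ch^{\delta'}$ on $S_h$ and $S_h^*$, for some $\delta'>0$. Hence
\[
\int_{\{\psi<h\}}(\psi+X)\,d\mu\le(n+\alpha+Ch^{\delta'})I(h).
\]
The same argument for $v$, pulled back by $Du$, gives this inequality with $Y,\beta$ in place of $X,\alpha$. Multiply the two inequalities by $p_1^2$ and $q_1^2$, and add. The integrand on the left becomes $\psi+\mathcal R$, where
\[
\mathcal R=p_1^2X+q_1^2Y-2p_1q_1\psi\ge(p_1X-q_1\psi)^2/X .
\]
Since $hI'-I=\int_{\{\psi<h\}}\psi\,d\mu$ for a.e.\ $h$, we obtain
\begin{equation}\label{mono}
\frac{hI'(h)}{I(h)}\le1+\kappa+Ch^{\delta'}-\mathcal E(h),\qquad
\mathcal E(h):=\frac1{I(h)}\int_{\{\psi<h\}}\mathcal R\,d\mu .
\end{equation}
Integrate from $h$ to $1$, and use $I(1)\gtrsim1$ and Lemma \ref{Lsec}. This gives
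\begin{equation}\label{mass}
h^{2\kappa}\exp\Big(2\int_h^1\mathcal E(t)\frac{dt}t\Big)\lesssim\mu(S_h)^2\lesssim a_h^\alpha b_h^\beta h^n .
\end{equation}
If $\alpha<\beta$, then \eqref{ab} yields $b_h^{\beta-\alpha}\gtrsim h^{2\kappa-n-\alpha}=h^{q_1(\beta-\alpha)}$, as claimed.

Let $\alpha=\beta$. Then \eqref{mass} and \eqref{ab} give $a_hb_h\gtrsim h$ and $\int_0^1\mathcal E\,dt/t\le C$. Also $(\psi-X)_+\le2\sqrt{\mathcal R\psi}$, so
\[
\int_{\{\psi<h\}}(\psi-X)_+\,d\mu\lesssim\sqrt{\mathcal E(h)}\,h\,\mu(S_h).
\]
For $0<\tau<1$, integration along a ray gives
\[
\tau^{-2}\psi(\tau x)\le\psi(x)+\int_\tau^1t^{-3}(\psi-X)_+(tx)\,dt .
\]
As in Lemma \ref{Lsec}$(iii)$, there is a set $G\subset\{\psi<h\}$ with $\mu(G)\gtrsim\mu(S_h)$ on which $d\gtrsim a_h$. Average over $G$ and use $f(x)\lesssim t^{-\alpha}f(tx)$. We find $x\in G$ with
\[
u(\tau x)\le\psi(\tau x)\le\tau^2h\big(1+C_\tau\sqrt{\mathcal E(h)}\big).
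\]
Thus $a_{\tau^2h}\ge c\tau a_h$ whenever $\mathcal E(h)\le C_\tau^{-2}$, with $c$ independent of $\tau$.

Fix $\tau<1/2$ with $\tau^{2\eps}\le c$, and let $h_i=\tau^{2i}$. Since $\mathcal E(h)\lesssim\mathcal E(t)$ for $h\le t\le2h$, we have $\sum_{i\ge1}\mathcal E(h_i)\le C$. Hence $a_{h_{i+1}}\ge\tau^{1+2\eps}a_{h_i}$ with at most $C_\eps$ exceptions, for which $a_{h_{i+1}}\ge\tau^2a_{h_i}$. Therefore $a_h\gtrsim h^{1/2+\eps}$. The bound for $b_h$ is symmetric.
\end{proof}

\subsection{A directional estimate}

The next lemma turns a depth bound into a growth bound. For positive densities, such estimates were proved in \cite{C96,CLW1,CLW2} by blow-up, using the uniform density property and Pogorelov's estimate. Our proof uses neither. It treats second differences as subsolutions, as in \cite{CC}, and uses a measure estimate for a contact set, in the spirit of \cite{CG,Sa}.

\begin{lemma}\label{Ldir}
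Normalise at a point of $\pom$. Let $|e|=1$, $s\ge1$, $\vartheta>0$, and suppose that
\[
d(te)\ge-C_0|t|^s\quad\text{for }t\in\R,\qquad a_h\ge h^\vartheta/C_0\quad\text{for }h\le1 .
\]
If $1<k<2$ and $k\vartheta<s$, then $u(te)\le C|t|^k$ for all $t\in\R$. The constant depends only on $C_0,s,\vartheta,k$ and the data.
\end{lemma}

\begin{proof}
Let $w_t(x)=\frac12\big(u(x+te)+u(x-te)\big)-u(x)$, so that $0\le w_t\le Ct$. Let $N$ be a large integer and $\Lambda=N^k$. Implicit constants in this proof do not depend on $N$. For $t_0>0$ put
\[
M=\max\big\{t^{-k}w_t(z):\ t\ge t_0,\ z\in\bom,\ u(z)\le\Lambda w_t(z)\big\}.
\]
The point $z=0$ is admissible and $u(\pm te)\le2w_t(0)$. It therefore suffices to bound $M$ independently of $t_0$.

Suppose that $M$ is very large. Let it be attained at $(z,t)$, and put $h=w_t(z)=Mt^k$. Then $t,h\to0$ as $M\to\infty$. By the definition of $M$,
\begin{equation}\label{max}
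w_\tau(x)\le\max\{M\tau^k,\ u(x)/\Lambda\}\qquad\text{for }x\in\bom,\ \tau\ge t .
\end{equation}
Since $u(z)\le\Lambda h$, \eqref{qs} and \eqref{tri} give $C_1\ge1$, independent of $N$, such that
\begin{equation}\label{C1}
u(x)\le C_1\big(P(x,y)+\Lambda h\big)\qquad\text{for }x\in\bom,\ y\in S^*_{\Lambda h}(z).
\end{equation}
Put $\theta=2C_1/\Lambda<1$, $H=h/(2\theta)$, and $S=S_{2C_1\Lambda h}(0)$. Then $H\approx\Lambda h$ and $S\subset S_{CH}(z)$, so
\begin{equation}\label{vert}
\mu(S)\lesssim\mu^*(S_H^*(z)).
\end{equation}

\emph{An approximate subsolution.} Take $\hat x\in S_h(0)$ with $d(\hat x)=a_h$. For a small $\rho=\rho(N)$, to be fixed below, let $S'=(1-2\rho)S+\rho\hat x\subset S$. Then $|S\setminus S'|\le2n\rho|S|$. For $x\in S'$, concavity gives
\[
d(x+\tau e)\ge\rho\big(a_h-C_0|\tau/\rho|^s\big)>0\qquad\text{for }|\tau|\le Lt,
\]
where $L=\rho\,(a_h/2C_0)^{1/s}/t$. As $t\le h^{1/k}$ and $k\vartheta<s$, we have $L\to\infty$ as $M\to\infty$. We may thus assume $L\ge N$. By concavity again, $d(x\pm te)\ge(1-1/L)d(x)$ on $S'$.

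The function $J(y,B)=(d_*(y)^\beta\det B)^{1/(n+\beta)}$ is concave on $\boms\times\{B\ge0\}$, being a weighted geometric mean of $d_*$ and $\det^{1/n}$. By \eqref{MA},
\[
F:=J(Du,D^2u)=\big(f/g_0(Du)\big)^{1/(n+\beta)}\qquad\text{in }\Om .
\]
For large $M$ we have $F(x\pm te)\ge(1-\theta/2)F(x)$ on $S'$. Let $U$ be a sufficiently fine mollification of $u+w_t$. Then $U$ is smooth and convex, $DU\in\boms$, and
\begin{equation}\label{sub}
0\le U-u-w_t\le h/4,\qquad J(DU,D^2U)\ge(1-\theta)F\quad\text{on }S' .
\end{equation}

\emph{The contact set.} For $y\in S_H^*(z)\cap\Om^*$, let $x$ be a maximum point of $U-u-\theta P(\cdot,y)$ over $\bom$. Let $\Gamma$ be the set of all such $x$. Comparison with $z$, followed by \eqref{max} and \eqref{C1}, gives
\[
h/4+\theta P(x,y)\le w_t(x)\le\tfrac\theta2P(x,y)+C_1h .
\]
Thus $P(x,y)\le\Lambda h$. Consequently $\Gamma\subset S$, and $w_t\ge h/4$ on $\Gamma$.

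Since $U$ lies above its tangent plane at $x$, the point $x$ also maximises $\xi\mapsto y_1\cdot\xi-u(\xi)$ over $\bom$, where $y_1=(DU(x)+\theta y)/(1+\theta)\in\Om^*$. Hence $x=Dv(y_1)$ is an interior point of $\Om$. It follows that the $C^1$ map $Z=((1+\theta)Du-DU)/\theta$ satisfies $Z(x)=y$ and $DZ(x)\ge0$. By the concavity of $J$,
\[
\theta J(Z,DZ)\le(1+\theta)F-J(DU,D^2U)\qquad\text{on }\Gamma .
\]
So $J(Z,DZ)\le2F/\theta$ on $\Gamma$, and by \eqref{sub}, $J(Z,DZ)\le2F$ on $G:=\Gamma\cap S'$. The area formula and \eqref{vert} give
\[
\mu(S)\lesssim\mu(G)+\theta^{-n-\beta}\mu(S\setminus S').
\]
Dividing by $(\max_Sd)^\alpha$, we get $|S|\lesssim|G|+\theta^{-n-\beta}\rho|S|$. We fix $\rho(N)$ so small that $|G|\gtrsim|S|$.

\emph{Conclusion.} For $x\in G$ the points $x\pm Nte$ lie in $\Om$, and by \eqref{max},
\[
u(x\pm Nte)\le2w_{Nt}(x)+2u(x)\le6C_1\Lambda h .
\]
Hence $G-ite\subset\hat S:=S_{6C_1\Lambda h}(0)$ for all integers $|i|\le N$. Moreover $|\hat S|\le3^n|S|$, and $w_{Nt}\le3N^kh$ on $\hat S$ by \eqref{max}. Integrating the identity
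\[
w_{Nt}(x)=\sum_{|i|<N}(N-|i|)\,w_t(x+ite)
\]
over $\hat S$, we obtain $3N^kh|\hat S|\ge N^2h|G|/4$. Thus $N^{2-k}\lesssim1$, which is false for large $N$. Choosing first $N$ and then $\rho$, we conclude that $M$ is bounded.
\end{proof}

\begin{corollary}\label{Cv}
Normalise at $z\in\pom$, and let $h\le1$. Then $S_h^*$ contains a ball of radius $c_\eps h^{1/2+\eps}$, and
\[
|x|\lesssim h^{1/2-\eps}\quad\text{on }S_h,\qquad |S_h^*|\gtrsim b_hh^{(n-1)/2+\eps}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{Ldepth}, $b_h\gtrsim h^{1/2+\eps}$. Apply Lemma \ref{Ldir} to $v$, with $s=1$ and arbitrary $e$. We obtain $v(y)\lesssim|y|^{2-\eps}$, so $S_h^*\supset c_\eps h^{1/2+\eps}\,\boms$. This gives the ball, and Lemma \ref{Lsec}$(ii)$ gives the bound on $S_h$. The convex set $S_h^*$ also contains a segment of length $b_h$, which gives the volume bound.
\end{proof}

\subsection{Obliqueness}

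If $\Om$ is convex and $C^{1,\sigma}$, and $0\in\pom$, then
\begin{equation}\label{dist}
0\le x\cdot\nu-d(x)\le C|x|^{1+\sigma}\qquad\text{in }\R^n .
\end{equation}
Indeed, if $\hat x\in\pom$ is nearest to $x$, then $|\hat x|\le2|x|$ and $d(x)=(x-\hat x)\cdot\nu(\hat x)\ge x\cdot\nu(\hat x)$.

\begin{lemma}\label{Lobl}
If $\pom^*\in C^1$ and $\pom\in C^{1,\sigma}$ with $\sigma>\sigma_1$, then $\nu\cdot\nu^*\ge c>0$ on $\pom$.
\end{lemma}

\begin{proof}
By continuity it suffices to prove positivity at each point. Lemma \ref{Lprod} shows that $\nu\cdot\nu^*\ge0$. Suppose that $\nu\cdot\nu^*=0$ at some point, and normalise there. If $\alpha=\beta$, then $a_hb_h=o(h)$ by Lemma \ref{Lprod}, contradicting Lemma \ref{Ldepth}.

Let $\alpha<\beta$ and let $h$ be small. We transfer the bound $b_h\gtrsim h^{q_1}$ to $a_h$, and then back to $b_h$. Put $L=\max_{S_h^*}|y|$. If $u(t\nu)=h$ with $t>0$, then $a_h\gtrsim t$ and $h\le t\nu\cdot Du(t\nu)\lesssim tL$. Hence $L\gtrsim h/a_h$.

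Take the convex combination, with weights $3/4$ and $1/4$, of a farthest point and a deepest point of $S_h^*$. This gives $y_0\in S_h^*$ with $|y_0|\ge L/2$ and $d_*(y_0)\ge b_h/4$. As in Lemma \ref{Lprod}, there is $\ell>0$ with
\[
y_-=y_0/2-\ell\nu\in S_h^*\cap\pom^* .
\]
Write $y_-=\tau y_0+\zeta$ with $\zeta\perp y_0$. We claim that $|\zeta|\ge d_*(y_0)/4$. Since $\nu\cdot\nu^*=0$, we have $(\frac12-\tau)\,y_0\cdot\nu^*=\zeta\cdot\nu^*$, while $y_0\cdot\nu^*\ge d_*(y_0)$. If the claim failed, then $\frac14<\tau<\frac34$, and $d_*(y_-)\ge\tau d_*(y_0)-|\zeta|>0$, which is absurd.

Thus $S_h^*$ contains a triangle of area at least $cLb_h$. It also contains the ball of Corollary \ref{Cv}, so
\[
|S_h^*|\gtrsim Lb_hh^{(n-2)/2+\eps}\gtrsim a_h^{-1}b_hh^{n/2+\eps}.
\]
By Lemma \ref{Lsec}, $a_h^\alpha h^n\gtrsim a_h^\alpha|S_h||S_h^*|\approx b_h^\beta|S_h^*|^2$. Therefore $a_h^{2+\alpha}\gtrsim b_h^{2+\beta}h^\eps$. We also have $a_h\gtrsim h$ by Lemma \ref{Lsec}$(i)$. Together these give
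\[
a_h\gtrsim h^{\vartheta+\eps},\qquad\vartheta=\min\Big\{1,\frac{2+\beta}{2+\alpha}q_1\Big\}=(1+\sigma_1)p_1 .
\]

As $\sigma>\sigma_1$ and $p_1>1/2$, we can choose $k\in(1/p_1,2)$ with $k\vartheta<1+\sigma$. The vector $\nu^*$ is tangent to $\pom$. By \eqref{dist} and Lemma \ref{Ldir}, $u(t\nu^*)\le Ct^k$. For $y\in S_h^*$ and $t=h^{1/k}$, it follows that
\[
t\,d_*(y)\le t\nu^*\cdot y\le u(t\nu^*)+v(y)\lesssim h .
\]
So $b_h\lesssim h^{1-1/k}$. Since $1-1/k>q_1$, this contradicts Lemma \ref{Ldepth}.
\end{proof}

\begin{remark}\label{Rsig}
If $\alpha=\beta$, then $\sigma_0=\sigma_1=0$. If $\alpha<\beta$, then $\sigma_1\le\sigma_0$ exactly when
\[
(n-2)\beta\le(2+\alpha)(2+\beta)\qquad\text{or}\qquad 2(1+\alpha)(n+\alpha)\le(\beta-\alpha)^2 .
\]
The first inequality always holds for $n\le4$. If it fails for $n=5$, then $\beta>4+2\alpha+\alpha\beta$. In that case $\beta-\alpha>4+5\alpha$, and the second holds.
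\end{remark}

\section{Proof of Theorem \ref{T1}}

By Lemma \ref{Lobl}, $\chi=\nu\cdot\nu^*\ge c$. Normalise at $z\in\pom$ and use the coordinates $(x',x_n)$ of Theorem \ref{T1}. In the dual coordinates, $y'$ is the orthogonal projection of $y$ on $\nu^\perp$, and $y_n=y\cdot\nu^*/\chi$. Both changes of variables preserve volume and are uniformly bi-Lipschitz. Both domains now lie in $\HH$. With $\sigma^*=\lambda/(2q)$, \eqref{dist} gives
\begin{equation}\label{dist2}
|d(x)-x_n|\lesssim|x|^{1+\sigma},\qquad|d_*(y)-\chi y_n|\lesssim|y|^{1+\sigma^*}.
\end{equation}
A \emph{profile at $z$} is a function \eqref{prof} with $\Theta=f_0(z)/(\chi^\beta g_0(z^*))$.

\begin{proof}[Proof of Theorem \ref{T1}]
There are five steps. Throughout, $h$ is small, uniformly in $z$.

\medskip\noindent{\bf Step 1.} We pass from the estimate for $v$ to one for $u$, and back. By Lemma \ref{Lprod} and its dual,
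\begin{equation}\label{ab2}
a_hb_h\approx h,\qquad x_n\lesssim a_h\ \text{ on }S_h,\qquad y_n\lesssim b_h\ \text{ on }S_h^* .
\end{equation}
Corollary \ref{Cv} gives $|S_h|\lesssim a_hh^{(n-1)/2-\eps}$ and $|S_h^*|\gtrsim b_hh^{(n-1)/2+\eps}$. By Lemma \ref{Lsec}$(iii)$, $a_h^{1+\alpha}\gtrsim b_h^{1+\beta}h^\eps$. Combining this with \eqref{ab2}, and recalling Lemma \ref{Ldepth}, we have
\begin{equation}\label{depths}
a_h\gtrsim h^{p+\eps},\qquad b_h\gtrsim h^{1/2+\eps}.
\end{equation}
Since $2p=1+\sigma_0<1+\sigma$, Lemma \ref{Ldir} applies in every tangential direction, with $s=1+\sigma$ and any $k\in(1,2)$. Hence $u(x',0)\lesssim|x'|^{2-\eps}$. The inequality $x'\cdot y'\le u(x',0)+v(y)$ then gives
\begin{equation}\label{ytan}
|y'|\lesssim h^{1/2-\eps}\qquad\text{on }S_h^* .
\end{equation}

\medskip\noindent{\bf Step 2.} We show that every blow-up is of the form \eqref{prof}. Let $E$ be the convex hull of $\{\pm y':y\in S_h^*\}$. Choose a positive symmetric matrix $Q$ with $QB_1'\subset E\subset\sqrt n\,QB_1'$, where $B_1'$ is the unit ball of $\R^{n-1}$. By \eqref{ytan} and Corollary \ref{Cv}, $\|Q\|+h\|Q^{-1}\|\lesssim h^{1/2-\eps}$. Rescale by
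\begin{equation}\label{resc}
x=h\big(Q^{-1}\tilde x',\,\tilde x_n/b_h\big),\quad y=\big(Q\tilde y',\,b_h\tilde y_n\big),\quad \tilde u=u/h,\quad\tilde v=v/h .
\end{equation}
Put $\tilde d=b_hd/h$, $\tilde d_*=d_*/(\chi b_h)$, $\tilde f_0=f_0/f_0(z)$ and $\tilde g_0=g_0/g_0(z^*)$. Then $D\tilde u$ pushes $\tilde\Theta\tilde f_0\tilde d^\alpha$ to $\tilde g_0\tilde d_*^\beta$, for a constant $\tilde\Theta$. Profiles at $z$ become the functions \eqref{prof} with constant $\tilde\Theta$.

By \eqref{dist2}--\eqref{depths}, in $B_R$ we have
\begin{align*}
|\tilde d-\tilde x_n|&\le C_Rh^{(1+\sigma)/2-p-\eps},\\
|\tilde d_*-\tilde y_n|&\le C_R\big(h^{\sigma^*/2-\eps}+b_h^{\sigma^*}\big).
\end{align*}
Recall that $b_h\lesssim h^\delta$. Hence there is $\eta\in(0,\frac12)$ such that, for every $R$,
\begin{equation}\label{flat}
|\tilde d-\tilde x_n|,\ |\tilde d_*-\tilde y_n|,\ |\tilde f_0-1|,\ |\tilde g_0-1|\le C_Rh^\eta\qquad\text{in }B_R,
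\end{equation}
wherever these functions are defined. In particular both rescaled domains tend to $\HH$.

By \eqref{ab2}, $\tilde S_1^*\subset B_C$. If $v(te_n)=h$ with $t>0$, then $h\le tv_n(te_n)\lesssim ta_h$, so $ce_n\in\tilde S_1^*$. With the choice of $Q$, this shows that the convex hull of $\pm\tilde S_1^*$ contains a ball $B_c$. By Lemma \ref{Lsec}$(ii)$, $\tilde S_1\subset B_C$. By Lemma \ref{Lsec}$(i)$, $\tilde u$ and $\tilde v$ are at least $c|\cdot|^{1+1/K}-C$ on their domains. Taking Legendre transforms, we get $0\le\tilde u,\tilde v\le C_R$ in $B_R$. By convexity, $\tilde S_1$ and $\tilde S_1^*$ contain the parts of the domains inside some $B_c$. Lemma \ref{Lsec}$(iii)$ now gives $\tilde\Theta\approx1$. By Remark \ref{Rinv}, $D\tilde u$ and $D\tilde v$ are uniformly H\"older continuous on bounded parts of the closed domains.

Take any $z_j\in\pom$ and $h_j\to0$. Along a subsequence, the rescaled potentials converge locally uniformly. Their gradients converge, uniformly on bounded parts of the closed domains, to mutually inverse homeomorphisms of $\overline\HH$. The push-forward relation passes to the limit. By (C), the limit of $\tilde u$ has the form \eqref{prof}. The concave functions $\tilde d,\tilde d_*$ are locally uniformly Lipschitz, so by (B) the convergence also holds in $C^2_{\rm loc}(\HH)$.

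\medskip\noindent{\bf Step 3.} For $h\le1$ define
\[
\mathbf e(z,h)=\frac1h\inf_\Phi\sup_{S_h(z)}|u-\Phi|,\qquad\mathbf e(h)=\sup_{z\in\pom}\mathbf e(z,h),
\]
where $u$ is normalised at $z$ and $\Phi$ runs over the profiles at $z$. By Step 2, $\mathbf e(h)\to0$ as $h\to0$, and $\mathbf e$ is bounded. We \emph{claim} that if \eqref{flat} holds with an exponent $\eta\in(0,\frac12)$, then
\begin{equation}\label{decay}
\mathbf e(h)\lesssim h^\eta .
\end{equation}
A pointwise perturbation result for this equation is proved in \cite[\S5]{JS}. We argue instead by blow-up, in the manner of Simon \cite{Si}.

Suppose that \eqref{decay} fails. Then the finite numbers $M_j=\sup_{h\le1}\mathbf e(h)/(h^\eta+1/j)$ tend to infinity. Choose $z_j,h_j$ with
\[
\epsilon_j:=\mathbf e(z_j,h_j)\ge\tfrac12M_j(h_j^\eta+1/j).
\]
Then $h_j\to0$, $\epsilon_j\to0$, and
\begin{equation}\label{pick}
h_j^\eta=o(\epsilon_j),\qquad\mathbf e(th_j)\le2\epsilon_j\max\{1,t^\eta\}\quad\text{for }th_j\le1 .
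\end{equation}
Let $u_j,\Om_j$ be the rescalings at $(z_j,h_j)$. Choose rescaled profiles $\Phi_j$, with matrices $A_j$, such that $|u_j-\Phi_j|\le2\epsilon_j$ on $\tilde S_1$. We may assume that $u_j,\Phi_j\to\Phi$, with coefficients $A,m$. Put $w_j=(u_j-\Phi_j)/\epsilon_j$.

\emph{Estimates at the boundary.} Let $\mathcal W_0$ be the span of $x_n^{1+\gamma}$ and the $x_ix_l$, $i,l<n$. We assign degree two to these functions. Let $\mathcal W$ be the sum of $\mathcal W_0$ and the affine functions of $x'$. For $\xi\in\R^{n-1}$ put
\[
\mathcal C_t(\xi)=\{x\in\overline\HH:|x'-\xi|^2+x_n^{1+\gamma}\le t\}.
\]
Fix $R,t>0$. We show that for all large $j$ and all $|\xi|\le R$ there is $W_t\in\mathcal W$ with
\begin{equation}\label{camp}
|w_j-W_t|\le Ct\max\{1,t^\eta\}\qquad\text{in }\overline{\Om_j}\cap\mathcal C_t(\xi).
\end{equation}
Here $C$ does not depend on $R$ or $t$, and $W_t\in\mathcal W_0$ if $\xi=0$.

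Let $\zeta$ be the lowest point of $\p\Om_j$ above $\xi$. By Step 2, $\overline{\Om_j}\cap\mathcal C_t(\xi)\subset\tilde S_{Ct}(\zeta)$ for large $j$. Let $\nu_j,\nu_j^*$ be the normals of the rescaled domains at $\zeta,\zeta^*$. By \eqref{pick}, on this set $u_j$ is within $C\epsilon_jt\max\{1,t^\eta\}$ of a function
\[
u_j(\zeta)+\zeta^*\cdot(x-\zeta)+\mathcal Q(x-\zeta)+c_1\big((x-\zeta)\cdot\nu_j\big)^{1+\gamma},
\]
where $c_1>0$ and $\mathcal Q\ge0$ is a quadratic form with kernel $\R\nu_j^*$. The last two terms are nonnegative and their sum is bounded, so their coefficients are at most $C_{R,t}$. By \eqref{flat} and convexity,
\[
|\nu_j-e_n|+|\nu_j^*-e_n|+\zeta_n+\zeta_n^*\le C_Rh_j^\eta .
\]
The function above is therefore within $C_{R,t}h_j^\eta=o(\epsilon_j)$ of an element of $\mathcal W$. If $\xi=0$, it lies in $\mathcal W_0$. Since $\Phi_j\in\mathcal W_0$, \eqref{camp} follows.

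Expand $W_{2t}-W_t$ about $(\xi,0)$. By \eqref{camp} and scaling, for large $j$ its coefficients of degree $l=0,1,2$ are $O(t^{1-l/2}\max\{1,t^\eta\})$. Sum over dyadic scales, starting from $|w_j|\le2$ on $\tilde S_1$. For each fixed $t$ and all large $j$ we obtain:
\begin{itemize}
\item[(a)] If $t\ge1$, then $|w_j|\le Ct^{1+\eta}$ in $\overline{\Om_j}\cap\mathcal C_t(0)$.
\item[(b)] If $t\le1$, the coefficients of $W_t$ of degree at most one are bounded by $C_R$, and those of degree two by $C_R\log(2/t)$. Thus $w_j$ oscillates by at most $C_R\sqrt t$ in $\overline{\Om_j}\cap\mathcal C_t(\xi)$.
\end{itemize}

\emph{The limit equation.} By \eqref{flat}, on compact subsets of $\HH$ the expression $\log\det D^2\phi+\beta\log\phi_n$ takes values at $\phi=u_j$ and $\phi=\Phi_j$ which differ by $O(h_j^\eta)$. So $w_j$ solves a linear elliptic equation with right-hand side $o(1)$. Its coefficients converge locally uniformly, by Step 2. Interior $W^{2,r}$ estimates, with (a) and (b), show that a subsequence of $w_j$ converges uniformly on bounded parts of $\overline{\Om_j}$. The limit $w$ satisfies \eqref{camp}, (a), (b), and
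\begin{equation}\label{lin}
\sum_{i,l<n}(A^{-1})_{il}w_{il}+\frac{x_n^{1-\gamma}}{m\gamma}\Big(w_{nn}+\beta\gamma\frac{w_n}{x_n}\Big)=0\qquad\text{in }\HH .
\end{equation}
Make a linear change of $x'$ and put $s=c\,x_n^{(1+\gamma)/2}$ for a suitable $c$. Then \eqref{lin} becomes
\[
\mathcal Lw:=\Delta_{x'}w+w_{ss}+\frac\omega sw_s=0,\qquad\omega=\frac{\alpha+\beta\gamma}{1+\gamma}>0 .
\]

By (b), $\mathcal LW_t$ is a constant of size $O(\log(2/t))$. Apply the interior gradient estimate to $w-W_t$ in a ball of radius $s/2$ centred at height $s$, with $t\approx s^2$. It follows that $Dw$ is locally bounded up to $\{s=0\}$, and that $w_s=O(s\log(1/s))$. So $w$ and its tangential difference quotients are weak solutions of $\operatorname{div}(s^\omega Dw)=0$ with zero conormal derivative. Iterating Caccioppoli's inequality gives
\[
\int_{B_R^+}s^\omega|D_{x'}^lw|^2\le C_lR^{-2l}\int_{B^+_{C_lR}}s^\omega w^2 .
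\]
By (a), $w$ grows at most with the power $2+2\eta<3$. For large $l$ the right-hand side thus tends to zero as $R\to\infty$. Hence $w$ is a polynomial in $x'$, of degree at most two. The coefficients $\varphi(s)$ of the nonconstant monomials satisfy $(s^\omega\varphi')'=0$ and $\varphi'(0)=0$, so they are constant. The equation then shows that the remaining coefficient is affine in $s^2$. Thus $w\in\mathcal W$.

By \eqref{camp} and (b) with $\xi=0$, we have $|w|\lesssim t\log(2/t)$ on $\mathcal C_t(0)$. Hence $w\in\mathcal W_0$. In the earlier variables, $w=\frac12\dot Ax'\cdot x'+\frac{\dot m}{1+\gamma}x_n^{1+\gamma}$, and \eqref{lin} reads
\[
\tr(A^{-1}\dot A)+(1+\beta)\dot m/m=0 .
\]
This is the linearisation of the constraint in \eqref{prof}. The profile with matrix $A_j+\epsilon_j\dot A$ therefore equals $\Phi_j+\epsilon_jw+o(\epsilon_j)=u_j+o(\epsilon_j)$ on $\tilde S_1$. This contradicts the definition of $\epsilon_j$, and proves \eqref{decay}.

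\medskip\noindent{\bf Step 4.} We prove \eqref{expan}. By \eqref{decay}, there is a profile at $z$, with matrix $A_h$, within $Ch^{1+\eta}$ of $u$ on $S_h$. By the compactness in Step 2, its rescaled matrix satisfies
\begin{equation}\label{AQ}
hQ^{-1}A_hQ^{-1}\approx I .
\end{equation}
Comparing the profiles of heights $h$ and $h/2$ on $\tilde S_{1/2}$, we get
\[
(1-Ch^\eta)A_h\le A_{h/2}\le(1+Ch^\eta)A_h .
\]
Start from a fixed small height $h_0$, where $A_{h_0}\approx I$. Then $A_h\approx I$ for all $h\le h_0$. Along dyadic heights, $A_h$ converges at the rate $h^\eta$ to a matrix $A\approx I$. The corresponding profile $\Phi_z$ satisfies $|u-\Phi_z|\lesssim h^{1+\eta}$ on $S_h$. Hence $|u-\Phi_z|\lesssim\Phi_z^{1+\eta}$ in $\bom$.

We now repeat the argument with better information. We have $a_h\approx h^p$, $b_h\approx h^q$, and by \eqref{AQ}, $Q\approx h^{1/2}I$. So the rescaled ball $B_R$ corresponds to points with $|x|\le C_Rh^{1/2}$ and $|y|\le C_Rh^q$. The four errors in \eqref{flat} are then at most $C_R$ times
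\[
h^{(1+\sigma)/2-p},\qquad h^{q\sigma^*},\qquad h^{\lambda/2},\qquad h^{q\sigma^*}.
\]
By \eqref{sig}, each is at most $h^{\lambda/2}$. Thus Step 3 and the preceding paragraph apply with $\eta=\lambda/2$. This proves $(i)$.

\medskip\noindent{\bf Step 5.} We prove $(ii)$ and $(iii)$. From now on take $Q=h^{1/2}I$ in \eqref{resc}, and replace $b_h$ by $h^q$. This changes the rescaling by a uniformly bi-Lipschitz linear map, and $\Phi_z$ is invariant under the new rescaling. By $(i)$, $|\tilde u-\Phi_z|\le C_Rh^{\lambda/2}$ in $\tilde\Om\cap B_R$. Hence $|\tilde v-\Psi_z|\lesssim h^{\lambda/2}$ on compact subsets of $\HH$, where
\[
\Psi_z(y)=\tfrac12A^{-1}y'\cdot y'+q\,m^{-1/\gamma}y_n^{1+1/\gamma}
\]
is the Legendre transform of $\Phi_z$.

The four errors in \eqref{flat} are $O(h^{\lambda/2})$ also in $C^{0,\lambda}_{\rm loc}$. For the first two this follows from concavity, and for the others from scaling. By (B), $\tilde u,\tilde v$ are bounded in $C^{2,\lambda}_{\rm loc}(\HH)$. The linear Schauder estimate for the differences gives
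\begin{equation}\label{sch}
\|\tilde u-\Phi_z\|_{C^{2,\lambda}(B_{1/2}(e_n))}+\|\tilde v-\Psi_z\|_{C^{2,\lambda}(B_{1/2}(e_n))}\lesssim h^{\lambda/2}.
\end{equation}

Let $x\in\Om$ be close to $\pom$, and let $z^*$ minimise $P(x,\cdot)$ on $\pom^*$. Then $x-z$ is parallel to $\nu^*$, so $x'=0$ in the coordinates at $z$. Since $P(x,z^*)\lesssim d(x)$, Lemma \ref{Lsec}$(iv)$ shows that $x_n$ is small. Hence $x_n\approx d(x)$. Evaluating \eqref{sch} at $e_n$, with $h^p=x_n$, we obtain
\[
d_*(Du(x))\approx h^q=x_n^\gamma,\qquad|D^2u(x)|\approx h^{1-2p}=x_n^{\gamma-1}.
\]
With (B), this proves \eqref{twoside}. The other assertions of $(ii)$ follow from \eqref{twoside}, the H\"older bound by integrating $D^2u$ in the convex domain $\Om$.

In the same way, each $y\in\Om^*$ close to $\pom^*$ can be written as $y=z^*+t\nu(z)$ with $t\approx d_*(y)$. Let $V(z,t)$ be the set which corresponds to $B_{1/2}(e_n)$ when $h^q=t$. It contains the ball of radius $ct^{1/(2q)}$ about $z^*+t\nu(z)$. Since $q\le1/2$, \eqref{sch} gives
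\[
|D^2(v-\Psi_z)|\lesssim t^{\lambda/(2q)},\qquad[D^2(v-\Psi_z)]_{C^{0,\lambda}}\lesssim1\qquad\text{in }V(z,t).
\]
Thus $D^2v$ is bounded in $\Om^*$, and uniformly $C^{0,\lambda'}$ on each $V(z,t)$. Put $\gamma_*=1/\gamma-1$. Using \eqref{flat}, we find bounded matrices $H_z,G_z$, with $G_z=0$ if $\gamma=1$, such that in the original coordinates
\begin{equation}\label{HG}
|D^2v-H_z-d_*^{\gamma_*}G_z|\lesssim t^{\lambda/(2q)}\qquad\text{in }V(z,t).
\end{equation}

Let $y=z^*+t\nu(z)$ and $\bar y=\bar z^*+\bar t\nu(\bar z)$, with $r=|y-\bar y|$ small. If $r<c\max\{t,\bar t\}^{1/(2q)}$, both points lie in one set $V$, and we are done. Otherwise $t,\bar t\lesssim r^{2q}$. By \eqref{sch}, $|Dv(y)-z|+|Dv(\bar y)-\bar z|\lesssim r$. As $Dv$ is Lipschitz, $|z-\bar z|\lesssim r$.

Let $T=Lr^{2q}$, with $L$ a large constant. Since $2q+\sigma>1$, for small $r$ the points $y+T\nu(z)$ and $\bar y+T\nu(\bar z)$ are within distance $2r$. So $V(z,t+T)$ and $V(\bar z,\bar t+T)$ have a common point, at which $d_*\approx T$. Apply \eqref{HG} there, for two fixed values of $L$ with a large ratio. This gives
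\[
|H_z-H_{\bar z}|+r^{2q\gamma_*}|G_z-G_{\bar z}|\lesssim r^\lambda .
\]
Applying \eqref{HG} at $y$ and $\bar y$, we conclude that
\[
|D^2v(y)-D^2v(\bar y)|\lesssim r^\lambda+|d_*(y)^{\gamma_*}-d_*(\bar y)^{\gamma_*}|\lesssim r^{\lambda'} .
\]
With (B), this proves $v\in C^{2,\lambda'}(\boms)$. Finally, $D^2v(z^*)=D^2\Psi_z(0)$ is injective on the tangent plane $\{y_n=0\}$. So the homeomorphism $Dv:\pom^*\to\pom$ is a $C^{1,\lambda'}$ diffeomorphism, and so is its inverse.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $y\in\Om^*$ be close to the boundary, and let $x=Dv(y)$. Let $h$ be the minimum of $P(x,\cdot)$ on $\pom^*$, attained at $z^*$. By convexity and \eqref{qs},
\[
\{P(x,\cdot)<h\}\subset\Om^*,\qquad\{P(\cdot,y)<h/K\}\subset\Om .
\]
Put $\Sigma=S_h^*(x)$. By Lemma \ref{Lsec}$(iv)$, $d_*(y)\lesssim h^\delta$. By \eqref{tri}, $S_h^*(z)\subset S^*_{Ch}(x)$. So by Corollary \ref{Cv} and Lemma \ref{Lsec}$(i)$, $\Sigma$ contains a ball of radius $c_\eps h^{1/2+\eps}$.

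Normalise at $x$. If $\xi\in\p\Sigma$ and $-\tau\xi\in\Sigma$, then $\xi\cdot Dv(\xi)\ge h$, and Lemma \ref{Lsec}$(ii)$ gives $\tau\le C$. Hence there is a linear map $T$ with $B_c\subset T\Sigma\subset B_C$, and $\|T\|\lesssim h^{-1/2-\eps}$. Let $\tilde v=h^{-1}v\circ T^{-1}$, and let $\tilde u$ be its dual potential. Then $\tilde v\ge|\cdot|/C-1$, so $\tilde u\le1$ in $B_{1/C}$. After decreasing $c$, we have $0\le\tilde u,\tilde v<1/K$ in $B_c$. Thus both rescaled domains contain $B_c$.

The rescaled functions $d,d_*$ are positive and concave in $B_c$, so their logarithms are uniformly Lipschitz in $B_{c/2}$. The rescaled $f_0,g_0$ are uniformly H\"older continuous, because the linear maps back to the original variables send $B_c$ into bounded sets. By Remark \ref{Rinv}, $D\tilde v$ is uniformly bi-H\"older near $0$, and $\tilde v$ has a uniform modulus of convexity there. Hence $\log\det D^2\tilde v$ has bounded H\"older seminorm in a fixed smaller ball. It is also bounded, since the image of that ball under $D\tilde v$ has volume $\approx1$.

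By (B), $|D^2\tilde v(0)|\le C$. Therefore
\[
|D^2v(y)|\lesssim h\|T\|^2\lesssim h^{-2\eps}\lesssim d_*(y)^{-2\eps/\delta}.
\]
As $\eps$ is arbitrary, the pointwise bound follows. The other assertions follow by integration and the Sobolev embedding, and by symmetry when $\alpha=\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $d_*(Du)\ge c\,d^\gamma$ near the origin, and normalise there. For small $h$, (A) and Lemma \ref{Lsec}$(i)$ give $b_h\gtrsim a_h^\gamma$. By \eqref{ab}, $a_h\lesssim h^p$.

For $x\in S_h$ we have $x/2\in S_h$ and $|x'|^{1+\sigma}\le x_n$. Hence
\[
a_h\ge d(x/2)\gtrsim x_n/2-|x'/2|^{1+\sigma}\gtrsim x_n ,
\]
and so $|S_h|\lesssim a_h^{1+(n-1)/(1+\sigma)}$. By Lemma \ref{Lsec}$(iii)$ and Corollary \ref{Cv},
\[
a_h^{1+\alpha+\frac{n-1}{1+\sigma}}\gtrsim b_h^{1+\beta}h^{\frac{n-1}2+\eps}\gtrsim a_h^{1+\alpha}h^{\frac{n-1}2+\eps}.
\]
Thus $a_h\gtrsim h^{(1+\sigma)/2+\eps}$. Since $(1+\sigma)/2<(1+\sigma_0)/2=p$, this contradicts $a_h\lesssim h^p$ as $h\to0$.
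\end{proof}

\end{document}
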